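\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\cI}{{\cal I}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cD}{{\cal D}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Iw}{{\rm Iw}}
\newcommand{\enonce}[2]{\medskip\noindent{\bf #1.} {\sl #2}\par\medskip}

\begin{document}

\title{The stable trace formula for the discrete spectrum\\ of reductive groups over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Over a number field, the endoscopic classification rests on Arthur's stabilization of the discrete part of the trace formula \cite{Astable}. For $p$-adic unitary groups, M{\oe}glin \cite{M} obtained much of what that formula was expected to give from two simpler tools: the transfer of ordinary orbital integrals, and the exponents of Jacquet modules. We show that over a function field these two tools give the stabilization itself, for every connected reductive group. No weighted orbital integral and no unipotent term occurs in the proof. In particular the weighted fundamental lemma \cite{CL}, \cite{HD} is not used.

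The local input consists of the following two statements, for the group considered and for those obtained from it by repeated passage to Levi subgroups and endoscopic groups:

\smallskip
(T) at every place, the Langlands--Shelstad transfer of test functions exists;

(FL) at almost every place, the fundamental lemma holds for the spherical Hecke algebra.
\smallskip

\noindent Both hold when the characteristic $p$ exceeds a constant depending only on the dimension of the group. For (FL) this is the theorem of Casselman, Cely and Hales \cite{CCH}. For (T) it is the theorem of Gordon and Hales \cite{GH}, together with the descent of \cite{LS2}. Both depend on Ng\^o's work \cite{N}. For inner forms of $GL(n)$, (FL) is trivial and (T) holds for every $p$ \cite{B1}. Our arguments impose no further condition on $p$.

Let then $F$ be the function field of a curve over a finite field, $\A$ its ring of ad\`eles, $G$ a connected reductive group over $F$ and $G^*$ its quasi-split inner form. Let $I^G_{disc}$ be the discrete part of the trace formula. It is the trace on the discrete spectrum, plus the usual contributions of singular points of the continuous spectrum (see \ref{disc}). Let $H$ run over the elliptic endoscopic data of $G$. When $G$ is quasi-split, one sets inductively
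$$
S^G_{disc}(f)=I^G_{disc}(f)-\sum_{H\neq G}\iota(G,H)\,S^H_{disc}(f^H).
$$

\enonce{Theorem}{Suppose that $p$ is large enough in terms of $\dim G$ or, more generally, that {\rm (T)} and {\rm (FL)} hold.

{\rm (i)} If $G$ is quasi-split, the distribution $S^G_{disc}$ is stable.

{\rm (ii)} For every $G$ and every test function $f$,
$$
I^G_{disc}(f)=\sum_H\iota(G,H)\,S^H_{disc}(f^H).
$$}

No condition of cuspidality or of support is put on $f$, and the identity covers the non-tempered and residual spectrum. For an inner form of the unitary group $U(n)$, the groups $H$ are the $U(n_1)\times U(n_2)$ with $n_1+n_2=n$ and $n_1\geq n_2$. The coefficient is $1$ if $n_2=0$, $1/4$ if $n_1=n_2$, and $1/2$ otherwise. This is the global counterpart of the decomposition of $I_{cusp}(U(n))$ by which packets are counted in \cite{M}. As an application we obtain, in every characteristic, the global Jacquet--Langlands correspondence and multiplicity one for all inner forms of $GL(n)$. The case of a division algebra is due to Badulescu and Roche \cite{BR}.

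The non-invariant trace formula over function fields is due to L.~Lafforgue \cite{Laf} for $GL(n)$, to Ngo Dac \cite{ND} for split groups, and to Labesse and Lemaire \cite{LL} in general. To our knowledge, the stabilization had not been carried beyond the elliptic terms for general $G$. Our starting point is Flicker's \cite{Fl}. At an auxiliary place $u$ we put a function attached to a large regular cocharacter $\mu$, an elementary function in the sense of Labesse \cite{Lab}. The geometric side is then regular elliptic, and it is stabilized by the method of Langlands and Kottwitz.

The difficulty is to recover the discrete part from the spectral side. Over a function field the intertwining operators are rational. Hence the spectral side is a finite sum of exponentials in $\mu$ on each cone of a finite family. Many of these come from the continuous spectrum, and they may dominate those of the cusp forms. We keep, on each cone, only the exponents whose real part lies in the closure of that cone. An orthogonality argument, of the kind found in Langlands' calculus of residues, shows that this discards every contribution of the poles of the global intertwining operators. What is left is $I^G_{disc}$, plus the discrete parts of the Levi subgroups evaluated on explicit spherical functions. These last terms are stabilized by induction, with a count of roots modelled on \cite{Acomb}.

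The bound on $p$ inherited from \cite{CCH} and \cite{GH} is not effective. We do not treat the twisted trace formula.

\section{Definitions}
\subsection{The discrete part\label{disc}}
A group $G$ always comes with an induced central torus $Z$ containing the maximal split central torus $A_G$, and with a unitary character $\zeta$ of $Z(F)\backslash Z(\A)$. Test functions are smooth, compactly supported modulo $Z(\A)$, and transform by $\zeta^{-1}$. Orbital integrals are taken with Tamagawa measures. We write $\Gamma$ for the absolute Galois group of $F$.

Fix a minimal Levi subgroup $M_0$ and a maximal compact subgroup $K$ in good position. For a Levi subgroup $M\supset M_0$ we use the usual notation $\cP(M)$, $W(M)$, $H_M$, $H_P$, with $\fa_M=\Hom(X^*(M/Z)_F,\R)$. Thus $\fa_G=0$. Sums weighted by $|W(M)|^{-1}$ are over conjugacy classes of Levi subgroups. The image of $H_M$ is a lattice in $\fa_M$. Let $X_M$ be the complex torus of its characters, and $X_M^1$ the subgroup of unitary ones.

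The torus $Z_M=ZA_M$ is induced. Let $\Xi_M$ be the set of unitary characters of $Z_M(F)\backslash Z_M(\A)$ extending $\zeta$. It is locally isomorphic to $i\fa_M^*$. We fix a Haar measure on $\fa_M$, and give $i\fa_M^*$ and $\Xi_M$ the dual measure. For $\xi\in\Xi_M$, let $I_P(\xi)$, acting on $\cH_P(\xi)$, be the representation induced from the discrete spectrum of $M$ with character $\xi$. Put
$$
I^G_{disc}(f)=\sum_M\frac1{|W(M)|}\sum_{w}\frac1{|\det(w-1)_{\fa_M}|}\sum_{\xi\in\Xi_M,\ w\xi=\xi}\tr\bigl(M_{P|P}(w)I_P(\xi,f)\bigr),
$$
where $w$ runs over the elements of $W(M)$ for which the determinant is not zero. For a given $f$ the sum is finite. We write it as $\sum_\pi a^G(\pi)\tr\pi(f)$; the $\pi$ are irreducible and unitary.

This applies to $(L,Z_L,\xi)$, for a Levi subgroup $L$ and $\xi\in\Xi_L$. For a smooth function $\varphi$ on $L(\A)$, compactly supported modulo $Z(\A)$ and transforming by $\zeta^{-1}$, put
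$$
\cI^L(\varphi)=\int_{\Xi_L}\ \sum_{\pi|_{Z_L}=\xi}a^L(\pi)\tr\pi(\varphi)\,d\xi .
$$
Define $\cS^L$ in the same way from $S^L_{disc}$. We write $f_L$ for a constant term of $f$, so that $\tr\pi(f_L)=\tr I_P(\pi,f)$.

\subsection{Endoscopy\label{endoscopy}}
Endoscopic data and transfer factors are those of \cite{LS1}; for function fields see \cite{D}. We put $\iota(G,H)=\tau(G)\tau(H)^{-1}|{\rm Out}(H)|^{-1}$, where $\tau$ is the Tamagawa number. As usual $f^H$ is a function on a $z$-extension of $H$, and the role of $Z$ is played there by the inverse image of $Z$. Changing the auxiliary data amounts to inflating along a central induced torus and twisting by an automorphic character. These operations commute with $I_{disc}$ and with transfer, hence inductively with $S_{disc}$. We omit the auxiliary data from the notation. A distribution is called stable if it vanishes on the functions whose strongly regular stable orbital integrals all vanish.

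Conjugation by $G_{ad}(\A)$ multiplies the transfer factor of $H$ by a character, trivial on $G_{ad}(F)$ and on the image of $G(\A)$. Only finitely many such characters are trivial on a given open subgroup, and each comes from finitely many data. So for all the functions whose orbital integrals are invariant under a fixed open subgroup of $G_{ad}(\A)$, one can take $f^H=0$ outside a fixed finite set of $H$.

\subsection{Levi subgroups\label{levi}}
Let $L$ be a Levi subgroup of $G^*$ and $L'$ an elliptic endoscopic datum of $L$, with semisimple element $s'$. The group ${\cal Z}_L^G=Z(\hat L)^\Gamma/Z(\hat G)^\Gamma$ is a connected torus. Each $s\in s'{\cal Z}^G_L$ defines an endoscopic datum $H_s$ of $G$ having $L'$ as a Levi subgroup. Its roots are the roots $\alpha$ of $G$ with $\alpha^\vee(s)=1$. If $H_s$ is elliptic, let $\iota_{L'}(G,H_s)$ be the inverse of the degree of the isogeny ${\cal Z}^G_L\to{\cal Z}^{H_s}_{L'}$; otherwise let it be $0$. We identify $\fa_{L'}$ with $\fa_L$, with the same measure.

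Let $A(H,L')$ be a finitely supported function of the isomorphism class of a pair formed by an elliptic datum and one of its Levi subgroups. Lemma 10.2 of \cite[I]{Astable}, which concerns only dual groups and their Galois actions, says that
$$
\sum_H\iota(G,H)\sum_{L'\subset H}\frac{A(H,L')}{|W^H(L')|}
=\sum_{L\subset G^*}\frac1{|W(L)|}\sum_{L'}\iota(L,L')\sum_{s}\iota_{L'}(G,H_s)A(H_s,L').\eqno(1)
$$
The terms $L'=H$ on the left correspond to the term $L=G^*$ on the right.

If $L$ comes from $G$, then $(f^{H_s})_{L'}$ is a transfer of $f_L$. If not, the Hasse principle for varieties of parabolic subgroups gives a place $v$ at which $L$ does not come from $G$. No maximal torus of $L'$ over $F_v$ then transfers to $G$, so the stable orbital integrals of $(f^{H_s})_{L'}$ vanish at $v$.

\subsection{The regular elliptic terms\label{elliptic}}
Let $T^G_{ell}(f)=\sum_\gamma\tau((G/Z)_\gamma)O_\gamma(f)$, where $\gamma$ runs over the strongly regular elliptic conjugacy classes of $(G/Z)(F)$. For $G$ quasi-split, let $ST^G_{ell}(f)=\tau(G/Z)\sum_\delta SO_\delta(f)$, where $\delta$ runs over the stable classes of such elements. This distribution is stable. One has
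$$
T^G_{ell}(f)=\sum_H\iota(G,H)\,ST^H_{ell}(f^H),\eqno(1)
$$
provided that only strongly $G$-regular classes are kept on the right. That proviso will be automatic for our functions. Formula (1) is the stabilization of Langlands and Kottwitz, in the form of \cite[\S6.4]{KS}. The arithmetic facts on which its proof rests all hold over $F$. They are Tate--Nakayama duality for tori, the vanishing of $H^1$ for simply connected groups \cite{Ha}, the formula for Tamagawa numbers \cite{GL}, \cite{Ro}, and the product formula for transfer factors \cite[\S6.4]{LS1}, \cite{D}.

\section{The auxiliary place}
\subsection{Choice of the place\label{place}}
Fix a test function $f$. An assertion holds for $u$ {\sl sufficiently split} if it holds for almost all the places that split completely in some finite separable extension of $F$. The extension may depend on $f$. Finitely many such assertions hold simultaneously at infinitely many places.

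We may thus suppose that $G$ is split at $u$, that $K_u$ is hyperspecial, that $\zeta_u$ is unramified, and that $f$ is the product of a function $f^u$ and the unit of the spherical Hecke algebra. Let $\varpi$ be a uniformizer and $q$ the cardinality of the residue field at $u$. Let $T_u\subset M_0$ be a split maximal torus over ${\cal O}_u$. Write $Y$ for its lattice of cocharacters, $\Phi$ for its roots and $W$ for its Weyl group. Write $\Phi_L$, $W_L$ for the analogues in $L$. Choose a Borel subgroup $B\supset T_u$, with positive roots $\Phi^+$ and Iwahori subgroup $\Iw$.

Unramified characters of $T_u(F_u)$ are viewed as characters of $Y$ through $y\mapsto y(\varpi)$. In particular so are the elements of $X_L$. We have $H_L(y(\varpi))=-(\log q)\,y_L$, where $y_L$ is the projection of $y$ to $\fa_L$.

For a spherical function $\varphi$ on $L(F_u)$, let $\hat\varphi$ be its Satake transform. Let $\bar\varphi$ be the mean of its finitely many conjugates under $T_{u,ad}(F_u)$.

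\enonce{Lemma}{For $u$ sufficiently split, $\cI^L(f^u_L\otimes\bar\varphi)=\cI^L(f^u_L\otimes\varphi)$ for all $L$ and all spherical $\varphi$.}

Let $S$ be a maximal $F$-torus of $L_{ad}$. The distribution $\cI^L$ is invariant under $L(\A)$ and, by transport of structure, under $L_{ad}(F)$. The functions $f^u_L\otimes\varphi$ are fixed by an open subgroup of $S(\A)$ that does not depend on $u$ or $\varphi$. So $t\mapsto\cI^L((f_L^u\otimes\varphi)^t)$ is invariant under a fixed open subgroup $U$ of $S(\A)$, which contains $S(F)$ and all $m$-th powers for some $m\geq 1$. The group $S(\A)/U$ is finitely generated and torsion, hence finite.

Let $E$ be a Galois splitting field of $S$. The norm defines a homomorphism from $X_*(S)\otimes(\A_E^\times/E^\times)$ to $S(\A)/U$. By class field theory it corresponds to a finite abelian extension of $E$. If $u$ splits completely in that extension, then $S(F_u)\subset U$. Since $S$ is split at $u$, the group $L_{ad}(F_u)$ is the product of $S(F_u)$ and the image of $L(F_u)$. The lemma follows.

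\subsection{Elementary functions\label{elementary}}
Let $e_\Iw$ be the idempotent attached to $\Iw$. For $\mu\in Y$ dominant and regular, let $e_\mu$ be the test function that acts in a representation $\pi$ by
$$
\delta_B^{-1/2}(\mu(\varpi))\,\pi(e_\Iw)\pi(\mu(\varpi))\pi(e_\Iw).
$$
Put $e_{w\mu}=e_\mu$ for $w\in W$, and $f_\mu=f^u\otimes e_\mu$. For every $\mu\in Y$, let $h_\mu$ be the spherical function with $\hat h_\mu(\chi)=\sum_{w\in W}\chi(w\mu)$.

We recall two standard facts (\cite{Ca}, \cite{Lab}). First, $\pi^\Iw$ maps isomorphically onto the unramified part of the normalized Jacquet module of $\pi$ along $B$, and $e_\mu$ becomes the action of $\mu(\varpi)$ when $\mu$ is dominant. So $Y$ acts on $\pi^\Iw$. We denote by $\Exp(\pi)$ the multiset of characters of this action. Second, every element of $\Iw\,\mu(\varpi)\,\Iw$ is conjugate to an element of $\mu(\varpi)T_u({\cal O}_u)$. The normalized orbital integral of $e_\mu$ is $1$ on that coset, when $T_u({\cal O}_u)$ has volume $1$.

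The orbital integrals of $e_\mu$ and of spherical functions are invariant under $G_{ad}({\cal O}_u)$. By \ref{endoscopy}, the data $H$ and $L'$ that we shall meet therefore lie in a finite set independent of $u$. We take $u$ so that they all split, their auxiliary data are unramified, and (FL) holds for them at $u$. Multiplication by an unramified unitary character of the $z$-extension then identifies test functions at $u$ with functions on the split group $H(F_u)$. This group has the same torus $T_u$, the transfer factor for normalized orbital integrals is $1$ on $T_u$, and spherical functions with the same Satake transform are transfers of one another. By the second fact, $\sum_{w\in W_H\backslash W}e^H_{w\mu}$ is a transfer of $e_\mu$. Hence \ref{elliptic}\,(1) gives
$$
T^G_{ell}(f_\mu)=\sum_H\iota(G,H)\sum_{w\in W_H\backslash W}ST^H_{ell}(f^{u,H}\otimes e^H_{w\mu}).\eqno(1)
$$
Put $V=(Y/X_*(Z))\otimes\R$.

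\enonce{Lemma}{If $\mu$ is far enough from a certain finite set of rational hyperplanes of $V$, then every $\gamma\in(G/Z)(F)$ with a $G(\A)$-conjugate in the support of $f_\mu$ is strongly regular and elliptic.}

The element $\gamma$ is strongly regular because $\mu$ has trivial stabilizer in $W$. If it is not elliptic, we may suppose that it lies in a proper standard Levi subgroup $M$. By the Iwasawa decomposition, $\sum_{v\neq u}H_M(\gamma_v)$ lies in a bounded set that depends only on $f^u$. At $u$ we have $H_M(\gamma_u)=-(\log q)(w\mu)_M$ for some $w\in W$. The product formula then bounds $(w\mu)_M$, which keeps $\mu$ near one of finitely many proper subspaces.

\section{Negligible functions}
\subsection{Definition\label{negligible}}
Identify $V$ with its dual by an inner product invariant under $W$ and under the action of $\Gamma$ on the based root datum. Everything below holds for any such inner product. One that is suitable for $G$ is also suitable for its endoscopic groups.

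We consider characters $\chi$ of $Y$ that are unitary on $X_*(Z)$, and put $\re\chi=\log|\chi|\in V$. An exponential polynomial is a finite sum $\sum P_\chi(\mu)\chi(\mu)$, where the $P_\chi$ are polynomials. Its exponents are the $\chi$ with $P_\chi\neq0$. It is determined by its values on the lattice points of any translate of an open cone.

A function of $\mu$ is {\sl piecewise exponential} if there is a finite arrangement of rational hyperplanes of $V$ such that, on each chamber $C$ and far enough from the walls, the function is an exponential polynomial. It is {\sl negligible} if moreover, for each $C$, no exponent on $C$ has its real part in the closure $\overline C$.

This property survives refinement of the arrangement. So the negligible functions form a vector space, stable under $W$ and under multiplication by unitary characters. We write $\equiv$ for equality modulo this space. Since the closed chambers cover $V$, we have:
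$$
\hbox{\sl an exponential polynomial on all of $Y$ that is negligible is zero.}\eqno(1)
$$

\subsection{Fourier coefficients of rational functions\label{fourier}}
Call {\sl binomial} a function $1-c\lambda(\beta)$ of $\lambda\in X_L$, where $c\in\C^\times$ and $\beta\neq0$ is in the image of $H_L$. It vanishes somewhere on $X^1_L$ exactly when $|c|=1$.

\enonce{Lemma}{Let $a$ be a rational function on $X_L$ whose denominator is a product of binomials $g_i=1-c_i\lambda(\beta_i)$. Let $\epsilon\in\fa_L^*$ be small and generic, and let $\chi$ be a character of $Y$ that is unitary on $X_*(Z_L)$. Then
$$
\mu\mapsto\int_{e^\epsilon X^1_L}a(\lambda)\,(\chi\lambda)(\mu)\,d\lambda
$$
is piecewise exponential. If one of its exponents on a chamber $C$ has real part in $\overline C$, then $\re\chi\in\overline C$, and the $\beta_i$ with $|c_i|=1$ span $\fa_L$.}

Consider a fraction with denominator $\prod_{i\in I}g_i^{m_i}$. If the $\beta_i$, $i\in I$, are linearly dependent, the $g_i^{m_i}$ satisfy a polynomial relation. Dividing it by one of its monomials of least degree expresses $1$ as a combination of Laurent monomials in the $g_i^{m_i}$, each having some positive exponent. Multiplying by this expression, we write the fraction as a sum of fractions with smaller sets $I$. So $a$ is a sum of fractions for which the $\beta_i$, $i\in I$, are independent.

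Expand each of them in geometric series on $e^\epsilon X_L^1$, and consider $\hat a(x)=\int a(\lambda)\lambda(x)d\lambda$ for $x$ in the image of $H_L$. If the $\beta_i$, $i\in I$, do not span $\fa_L$, the fraction contributes only within a bounded distance of a hyperplane. If they form a basis, then far from the walls it contributes an exponential polynomial on one simplicial cone and zero outside. The exponents are common zeros $\lambda_0$ of the $g_i$, $i\in I$. This proves the first assertion, with exponents of the form $\chi\lambda_0$.

Let $\lambda_0$ be an exponent of $\hat a$ on the chamber into which $C$ is sent by $\mu\mapsto H_L(\mu(\varpi))$. Let $\eta\in V$ be its real part as a character of $Y$. The function $\hat a$ does not change when $\epsilon$ is replaced by $t\epsilon$ with $0<t\leq1$. So it is $O(e^{t\epsilon(x)})$ for each such $t$. It follows that $\langle\eta,\cdot\rangle\leq0$ on $\overline C$.

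Now $\eta$ lies in the subspace spanned by $X_*(A_L)$, to which $\re\chi$ is orthogonal. If $\re\chi+\eta\in\overline C$, then
$$
0\geq\langle\eta,\re\chi+\eta\rangle=\|\eta\|^2 .
$$
Thus $\eta=0$ and $\re\chi\in\overline C$. Moreover $\lambda_0$ is unitary, so $|c_i|=1$ for the $i$ in a set $I$ that gives a basis.

\section{The spectral side for elliptic test functions\label{spectral}}
We use Arthur's $(G,M)$-families and his polynomials $\theta_Q$ \cite[\S6]{Ainv}. Let $\pi$ be a representation with $a^L(\pi)\neq0$ and let $P\in\cP(L)$. Induced representations are realized on functions on $K$. Put
$$
\cM_L(\pi)=\lim_{\Lambda\to0}\sum_{R\in\cP(L)}M_{R|P}(\pi)^{-1}M_{R|P}(\pi_\Lambda)\,\theta_R(\Lambda)^{-1},
$$
where the $M_{R|P}$ are the global intertwining operators.

\enonce{Proposition}{Let $\varphi$ be a test function such that every $\gamma\in(G/Z)(F)$ with a $G(\A)$-conjugate in its support is strongly regular and elliptic. Then
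$$
T^G_{ell}(\varphi)=\sum_L\frac1{|W(L)|}\int_{\Xi_L}\ \sum_{\pi|_{Z_L}=\xi}a^L(\pi)\tr\bigl(\cM_L(\pi)I_P(\pi,\varphi)\bigr)\,d\xi .
$$}

This is a form of the spectral expansion of \cite{LL} from which the terms that oscillate in the truncation parameter have been removed. We derive it from the inner product formula.

Restrict all spaces to the vectors fixed by a compact open subgroup under which $\varphi$ is biinvariant. Only finitely many components of each $\Xi_M$ then occur. They are compact, and the $\cH_P(\xi)$ are finite dimensional. Below, the truncation parameter $T$ tends to infinity in a closed cone with non-empty interior, contained apart from $0$ in the open positive chamber. We use the following results of \cite{Mo}, \cite{MW} and \cite{LL}.

(a) The kernel of $\varphi$ is
$$
K(x,y)=\sum_M\frac1{|W(M)|}\int_{\Xi_M}\sum_\phi E(x,I_P(\xi,\varphi)\phi)\overline{E(y,\phi)}\,d\xi,
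$$
where $\phi$ runs over an orthonormal basis of $\cH_P(\xi)$. The norm is taken with the measure on $Z(\A)Z_M(F)\backslash Z_M(\A)$ dual to $d\xi$.

(b) For $T$ large, the truncation operator acts on functions of the given level as multiplication by the characteristic function of a compact set. These sets exhaust $Z(\A)G(F)\backslash G(\A)$.

(c) Let $\phi\in\cH_P(\xi)$ and $\phi'\in\cH_P(\xi')$ be unit vectors. Up to an error that tends uniformly to $0$, the truncated inner product of $E(\phi)$ and $E(\phi')$ is
$$
\sum_{w\in W(M)}\sum_{Q\in\cP(M)}\int (M_{Q|P}(w)\phi)(x)\,\overline{(M_{Q|P}(1)\phi')(x)}\,dx .\eqno(1)
$$
The integral is over the $x\in Z(\A)M(F)N_Q(\A)\backslash G(\A)$ for which $H_Q(x)-Y_Q(T)$ lies in the cone generated by the negative coroots of $Q$. Here $(Y_Q(T))$ is Arthur's orthogonal set. The integral is a geometric series, defined by analytic continuation, and for each $w$ the sum over $Q$ is smooth in $(\xi,\xi')$. This is the function field version of \cite{Ainner}.

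Let $\omega(T)$ be the expression obtained from (a) by putting $x=y$ and replacing the integral over $x$ by (1). By hypothesis $K(x,x)$ is a sum over finitely many regular elliptic classes. So it is integrable, with integral $T^G_{ell}(\varphi)$. By (b) and (c), $\omega(T)$ tends to $T^G_{ell}(\varphi)$. The function $\omega$ is defined for all $T$ and has polynomial growth. Hence $\omega*\beta$ has the same limit, if $\beta$ is a Schwartz function of integral $1$. Choose $\beta$ so that its Fourier transform has small support and is $1$ near $0$.

For generic $(\xi,\xi')$, the integral in (1), as a function of $Y_Q(T)$, is a unitary character times a bounded periodic function. Unfolding gives its Fourier series:
$$
\sum_{\Lambda\in i\fa_M^*,\ w\xi=\xi'e^\Lambda}e^{\Lambda(Y_Q(T))}\theta_Q(\Lambda)^{-1}\bigl\langle e^{-\Lambda\circ H_Q}M_{Q|P}(w)\phi,\,M_{Q|P}(1)\phi'\bigr\rangle .
$$
Convolution with $\beta$ multiplies the term $\Lambda$ by $\hat\beta_Q(\Lambda)$. Here $(\hat\beta_Q)$ is a $(G,M)$-family with small support, equal to $1$ near $0$. At most one $\Lambda$ survives. Sum over $Q$ and let $\xi'$ tend to $\xi$.

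Let $L$ be the Levi subgroup for which $\fa_L$ is the space fixed by $w$. Only the points $\xi=\xi_0e^\nu$ remain, with $w\xi_0=\xi_0$ and $\nu\in i(\fa_M^L)^*$ small, and then $\Lambda=(w-1)\nu$. So the contribution of $(M,w)$ to $\omega*\beta$ is
$$
\frac1{|W(M)|\,|\det(w-1)_{\fa_M^L}|}\int_{\Xi_M^w}\int_{i(\fa_M^L)^*}\sum_{Q\in\cP(M)}e^{\Lambda(Y_Q(T))}d_Q(\Lambda)\theta_Q(\Lambda)^{-1}\,d\Lambda\,d\xi_0 .
$$
Here $d_Q(\Lambda)$ is the smooth, compactly supported $(G,M)$-family
$$
\hat\beta_Q(\Lambda)\tr\bigl(M_{Q|P}(\xi)^{-1}M_{Q|P}(\xi e^\Lambda)M_{P|P}(w)I_P(\xi,\varphi)\bigr),
$$
in which $\xi$ is viewed as a function of $\xi_0$ and of the projection of $\Lambda$ to $i(\fa_M^L)^*$.

For such a family, the Euclidean calculation of \cite[\S\S3--4]{Aeis} shows that the inner integral differs by $o(1)$ from the polynomial in $T$
$$
\lim_{\Lambda\to0}\ \sum_{R\in\cP(L)}e^{\Lambda(Y_R(T))}d_R(\Lambda)\theta_R(\Lambda)^{-1},\qquad\Lambda\in i\fa_L^* .
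$$
Thus $\omega*\beta$ is asymptotic to a polynomial. Since it has a limit, that polynomial is constant. Evaluate it at the point $T_0$ where all the $Y_Q(T)$ coincide. The exponentials then drop out of the limit. Grouping the pairs $(M,w)$ according to $L$, and using the definition of $a^L$, we obtain the proposition.

\section{Jacquet modules and weighted characters}
\subsection{Dominant exponents\label{dominant}}
Let $\pi_u$ be an irreducible constituent of an unramified principal series $I^L(\chi_0)$ of $L(F_u)$. Let $n(\pi_u)$ be the proportion of spherical representations among its conjugates under $T_{u,ad}(F_u)$. For spherical $\varphi$ we have
$$
\tr\pi_u(\bar\varphi)=n(\pi_u)\hat\varphi(\chi_0).\eqno(1)
$$

\enonce{Lemma}{If $\re\chi$ is dominant for $L$, the multiplicity of $\chi$ in $\Exp(\pi_u)$ is $n(\pi_u)$ times its multiplicity in the family $(\chi_0\circ w)_{w\in W_L}$.}

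We may suppose $\chi=\chi_0$. Let $L_\chi$ be the Levi subgroup of $L$ over $F_u$ that centralizes $\re\chi$. The principal series $I^{L_\chi}(\chi)$ is unitary up to a twist. It is a sum of irreducible representations $\tau_1,\dots,\tau_k$, which $T_{u,ad}(F_u)$ permutes transitively \cite{Ke}. Exactly one of them is spherical, so they are distinct.

Let $J_i$ be the Langlands subrepresentation of the representation of $L(F_u)$ induced from $\tau_i$. The exponents of $I^L(\chi)$ with real part $\re\chi$ are those of $I^{L_\chi}(\chi)$. By Frobenius reciprocity they all occur in $\oplus J_i$. Conjugation by $T_{u,ad}(F_u)$ does not change exponents. So each $J_i$ carries the fraction $1/k$ of the multiplicity of $\chi$, and the other constituents carry none.

By the formula of Gindikin and Karpelevich, the intertwining operator whose image is $\oplus J_i$ does not kill the spherical vector. So the spherical constituent is one of the $J_i$. Hence $n(J_i)=1/k$, and $n$ vanishes on the other constituents.

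\subsection{The weighted character of an elementary function\label{weighted}}
Let $W^L$ be the set of $w\in W$ such that $w\Phi^+\supset\Phi^+\cap\Phi_L$. For Levi subgroups $L\subset L_1$ over $F$, let $\cD_L^{L_1}$ be the set of subsets $D\subset\Phi_{L_1}$ such that $(\alpha^\vee_L)_{\alpha\in D}$ is a basis of $\fa_L^{L_1}$. Let $\vol(D)$ be the covolume of the lattice generated by this basis. Put
$$
c(z)=\frac{1-q^{-1}z}{1-z},\qquad b(z)=(\log q)\frac{z}{z-1},\qquad g(z)=-(\log q)\frac{zc'(z)}{c(z)}=b(z)-b(z/q).
$$

\enonce{Proposition}{Let $a^L(\pi)\neq0$ and let $\mu$ be dominant and regular. As a rational function of $\lambda\in X_L$, the trace $\tr(\cM_L(\pi_\lambda)I_P(\pi_\lambda,f_\mu))$ is equal to
$$
\sum_{w\in W^L}\ \sum_{\chi\in\Exp(\pi_u)}(\chi\lambda)(w\mu)\sum_{L_1\supset L}m_{L_1}(\lambda)\sum_{D\in\cD_L^{L_1},\ D\subset-w\Phi^+}\vol(D)\prod_{\alpha\in D}g\bigl((\chi\lambda)(\alpha^\vee)\bigr).\eqno(1)
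$$
The $m_{L_1}$ are rational functions independent of $\mu$. Their denominators are products of binomials that do not vanish on $X^1_L$, and $m_G(\lambda)=\tr\pi^u_\lambda(f^u_L)$.}

Both sides are zero unless $\pi_u$ embeds in an unramified principal series $I^L(\chi_0)$, so we assume that it does. For $R\in\cP(L)$ let $\Sigma_R\subset\Phi$ be the set of roots in its unipotent radical. Let $N_{R|P}(\lambda)$ be the standard intertwining operator for $\pi_{u,\lambda}$, divided by
$$
\prod_{\alpha\in\Sigma_P\cap-\Sigma_R}c\bigl((\chi_0\lambda)(\alpha^\vee)\bigr).
$$
On the full principal series this is the normalization that fixes the spherical vector. So these operators are multiplicative.

Since $\pi_u$ is unitary, $\overline{\chi}_0^{\,-1}$ is $W_L$-conjugate to $\chi_0$. Hence $N_{P|R}(\lambda)$ is the adjoint of $N_{R|P}(\lambda)$ for $\lambda\in X_L^1$, and both are unitary. Write $M_{R|P}(\pi_\lambda)=N_{R|P}(\lambda)\otimes M^u_{R|P}(\lambda)$. The global operator is rational in $\lambda$ and unitary on $X_L^1$ \cite[Ch.~IV]{MW}. So $M^u_{R|P}$ and its inverse are products of operators attached to adjacent parabolic subgroups. Each of these is a rational function of one variable $\lambda(\beta)$, unitary on the unit circle and therefore without poles there. Consider the scalar $(G,L)$-family
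$$
m_R(\Lambda)=\tr\bigl(M^u_{R|P}(\lambda)^{-1}M^u_{R|P}(\lambda e^\Lambda)I_P(\pi^u_\lambda,f^u)\bigr).
$$
The numbers $m_{L_1}(\lambda)$ attached to it have the stated properties.

We now work at $u$. Evaluation at representatives of $W^L$ in $K_u$ identifies $I_R(\pi_{u,\lambda})^\Iw$ with $\oplus_{w\in W^L}\pi_u^{\Iw\cap L}$, independently of $\lambda$. The set $Rw\,\Iw$ meets only those double cosets $RxB$ whose closure contains $RwB$. By the geometric lemma, the action of $Y$ is therefore block triangular, for an order on $W^L$ that depends only on $R$. On the diagonal block $w$, the element $y$ acts as $wy$ does on $\pi_{u,\lambda}^{\Iw\cap L}$. Let $t_y(\lambda)$ be this block diagonal action.

Since $L$ is the centralizer of $A_L$, distinct blocks have no exponent in common when $\lambda$ is generic. So there is a unique block unipotent triangular operator $U_R(\lambda)$, rational in $\lambda$, such that every $y$ acts by $U_R(\lambda)t_y(\lambda)U_R(\lambda)^{-1}$. For the same reason,
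$$
N_{R|P}(\lambda)=U_R(\lambda)C_R(\lambda)U_P(\lambda)^{-1}
$$
with $C_R(\lambda)$ block diagonal. We claim that its block $w$ is the rational function $k_{R,w}/k_{P,w}$ of the commuting operators by which $Y$ acts on $\pi_{u,\lambda}^{\Iw\cap L}$, where
$$
k_{R,w}(\chi)=\prod_{\alpha\in\Sigma_R\cap-w\Phi^+}c(\chi(\alpha^\vee)).
$$

The constructions are compatible with passage to a subrepresentation, and on $I^L(\chi_0)$ they are rational in $\chi_0$. So it is enough to check the claim for a full principal series with $\chi=\chi_0\lambda$ generic. Let $B'\subset R$ be the Borel subgroup with $B'\cap L=B\cap L$. For $x\in W$, let $\phi_x\in I_{B'}(\chi)^\Iw$ be the eigenvector of character $\chi\circ x$ with $\phi_x(x)=1$. The dual basis consists of the intertwining integrals from $B'$ to $xBx^{-1}$, evaluated at $x$. So by the formula of Gindikin and Karpelevich the spherical vector is
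$$
\sum_{x\in W}\Bigl(\prod_{\alpha\in\Sigma_{B'}\cap-x\Phi^+}c(\chi(\alpha^\vee))\Bigr)\phi_x ;
$$
see \cite[\S3]{Ca}. The operator $N_{R|P}$ preserves the spherical vector and each of its eigencomponents. The factors with $\alpha\in\Phi_L$ are the same for $R$ and $P$. This proves the claim.

Put $\lambda'=\lambda e^\Lambda$. The limit that defines $\cM_L$ is unchanged if all its terms are multiplied on the right by the same smooth operator, equal to $1$ at $\Lambda=0$. We use $U_P(\lambda')U_P(\lambda)^{-1}$. The trace at $u$ of the term $R$ becomes
$$
\tr\bigl(C_R(\lambda)^{-1}\,U_R(\lambda)^{-1}U_R(\lambda')\,C_R(\lambda')\,t_\mu(\lambda)\bigr).
$$
The factor $U_R(\lambda)^{-1}U_R(\lambda')$ is block unipotent triangular and the others are block diagonal. It can therefore be deleted, and the trace is
$$
\sum_{w\in W^L}\sum_{\chi\in\Exp(\pi_u)}(\chi\lambda)(w\mu)\,\frac{k_{R,w}(\chi\lambda')}{k_{R,w}(\chi\lambda)}\cdot\frac{k_{P,w}(\chi\lambda)}{k_{P,w}(\chi\lambda')} .
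$$
The second quotient does not depend on $R$ and is $1$ at $\Lambda=0$, so it plays no role. The first is a $(G,L)$-family $\kappa_R(\Lambda)$, a product over $\alpha\in\Sigma_R$ of functions of $\Lambda(\alpha_L^\vee)$. For such a family, $(\kappa m)_L=\sum_{L_1}\kappa_L^{L_1}m_{L_1}$ \cite[Cor.~6.5]{Ainv}. Moreover $\kappa_L^{L_1}$ is the sum, over the bases $D$, of $\vol(D)$ times the product of the first derivatives of those functions \cite[Lemma~7.1]{Aeis}. This gives (1).

\section{The terms attached to Levi subgroups}
\subsection{Two families of spherical functions\label{spherical}}
For $\mu$ regular, put
$$
\hat\psi^G_{L,\mu}(\chi)=\sum_{w\in W}\chi(w\mu)\sum_{D}\vol(D)\prod_{\alpha\in D}b(\chi(\alpha^\vee)),
$$
where $D$ runs over the elements of $\cD^G_L$ such that $\alpha(w\mu)<0$ for all $\alpha\in D$. Let $v^G_L$ be the covolume of the lattice in $\fa_L$ generated by all the $\alpha_L^\vee$. Define $\hat\sigma^G_{L,\mu}$ by the same formula, with $v_L^G$ in place of $\vol(D)$. For $L=G$, both are equal to $\hat h_\mu$.

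\enonce{Lemma}{{\rm (i)} These functions are the Satake transforms of spherical functions $\psi^G_{L,\mu}$ and $\sigma^G_{L,\mu}$ on $L(F_u)$.

{\rm (ii)} Let $L'$ be an elliptic endoscopic datum of $L$ that is split at $u$. With the notation of \ref{levi},
$$
\hat\psi^G_{L,\mu}=\sum_s\iota_{L'}(G,H_s)\sum_{w\in W_{H_s}\backslash W}\hat\sigma^{H_s}_{L',w\mu}.
$$}

Both functions are $W_L$-invariant, with at most simple poles along the divisors $\chi(\alpha^\vee)=1$. The terms that are singular on such a divisor are those in which $D$ contains $\alpha$ or $-\alpha$. Pair them by $(w,D)\mapsto(s_\alpha w,s_\alpha D)$. The set $s_\alpha D$ is again in $\cD^G_L$ and has the same volume. On the divisor we have $\chi\circ s_\alpha=\chi$, and $b(z)+b(z^{-1})$ is constant. So the poles cancel, which proves (i).

The character lattice of the torus ${\cal Z}^G_L$ is the lattice generated by the $\alpha^\vee_L$, and likewise for ${\cal Z}^{H_s}_{L'}$. Hence $\iota_{L'}(G,H_s)\,v^{H_s}_{L'}=v^G_L$ when $H_s$ is elliptic. Fix $D\in\cD^G_L$. The roots of $H_s$ include $D$ exactly when $\alpha^\vee(s)=1$ for all $\alpha\in D$, and $H_s$ is then elliptic. These equations have $\vol(D)/v^G_L$ solutions in $s'{\cal Z}^G_L$. So the pair $(w,D)$ has the same coefficient on both sides of (ii).

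\subsection{The trace formula modulo negligible functions\label{congruence}}
\enonce{Proposition}{For $u$ sufficiently split,
$$
T^G_{ell}(f_\mu)\equiv I^G_{disc}(f^u\otimes h_\mu)+\sum_{L\neq G}\frac1{|W(L)|}\,\cI^L(f^u_L\otimes\psi^G_{L,\mu}).
$$}

Both sides are $W$-invariant, so we consider only the chambers contained in the dominant cone. By \ref{elementary}, the proposition of Section \ref{spectral} applies to $f_\mu$. The coefficients $a^L(\pi)$ are invariant under twisting by $X^1_L$. So the term indexed by $L$ is a finite linear combination, independent of $\mu$, of the integrals over $X_L^1$ of the functions \ref{weighted}\,(1). Such a function is holomorphic near $X_L^1$. We move the contour to $e^\epsilon X^1_L$ and integrate term by term.

The central character of $\pi$ is unitary. So each term has the form considered in \ref{fourier}, in the variable $w\mu$. It follows that a term is negligible when $\re(\chi\circ w)$ is not dominant, whatever its binomial denominators are.

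Suppose that $\re(\chi\circ w)$ is dominant. Then $|\chi(\alpha^\vee)|\leq1$ for all $\alpha\in-w\Phi^+$. So for $\alpha\in D$ the function $b((\chi\lambda)(\alpha^\vee)/q)$ has no pole on $X^1_L$, and neither has $m_{L_1}$. Expand each $g(z)$ as $b(z)-b(z/q)$. The binomials that vanish on $X_L^1$ can span $\fa_L$ only if $L_1=G$ and $b(z)$ is chosen in every factor. By \ref{fourier}, all the other terms are negligible. We may therefore replace \ref{weighted}\,(1) by
$$
\tr\pi^u_\lambda(f^u_L)\sum_{w\in W^L}\ \sum_{\chi\in\Exp(\pi_u)}(\chi\lambda)(w\mu)\sum_{D\in\cD^G_L,\ D\subset-w\Phi^+}\vol(D)\prod_{\alpha\in D}b\bigl((\chi\lambda)(\alpha^\vee)\bigr).
$$

If $w\in W^L$ and $\re(\chi\circ w)$ is dominant, then $\re\chi$ is dominant for $L$. By \ref{dominant}, we change only negligible terms on replacing $\Exp(\pi_u)$ by $n(\pi_u)$ times the family $(\chi_0\circ w')_{w'\in W_L}$. Since $W=W_LW^L$, the integrand becomes
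$$
\tr\pi^u_\lambda(f^u_L)\;n(\pi_u)\,\hat\psi^G_{L,\mu}(\chi_0\lambda)=\tr\pi_\lambda\bigl(f^u_L\otimes\bar\psi^G_{L,\mu}\bigr),
$$
by \ref{dominant}\,(1). It has no poles, and we move the contour back. The term indexed by $L$ is thus congruent to $\cI^L(f^u_L\otimes\bar\psi^G_{L,\mu})$, also when $L=G$. The lemma of \ref{place} removes the bar and ends the proof.

\section{Stabilization\label{stabilization}}
We prove the theorem of the introduction, together with a stable form of \ref{congruence} that is needed for the induction.

\enonce{Theorem}{Assume {\rm (T)} and {\rm (FL)}.

{\rm (i)} If $G$ is quasi-split, $S^G_{disc}$ is stable.

{\rm (ii)} For every $G$ and $f$, one has $I^G_{disc}(f)=\sum_H\iota(G,H)S^H_{disc}(f^H)$.

{\rm (iii)} Let $G$ be quasi-split, $f$ a test function and $u$ sufficiently split. Then $\mu\mapsto S^G_{disc}(f^u\otimes h_\mu)$ is an exponential polynomial on $Y$, and
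$$
ST^G_{ell}(f_\mu)\equiv S^G_{disc}(f^u\otimes h_\mu)+\sum_{L\neq G}\frac1{|W(L)|}\,\cS^L(f^u_L\otimes\sigma^G_{L,\mu}).
$$}

We argue by induction on the number of roots. So the theorem holds for the proper Levi subgroups of $G$ and of $G^*$, and for the endoscopic groups $H\neq G^*$ and their Levi subgroups. Fix $f$ and its transfers. Take $u$ sufficiently split for all of them.

For a Levi subgroup $L'$ of $H$, other than $L'=H=G^*$, put
$$
A_\mu(H,L')=\sum_{w\in W_H\backslash W}\cS^{L'}\bigl((f^{u,H})_{L'}\otimes\sigma^H_{L',w\mu}\bigr).
$$
By (FL), $A_\mu(H,H)=S^H_{disc}((f^u\otimes h_\mu)^H)$.

Let $L\neq G$. Apply (ii) to $L$ and integrate over $\Xi_L$. Then use (FL) at $u$ and part (ii) of the lemma of \ref{spherical}. This gives
$$
\cI^L(f^u_L\otimes\psi^G_{L,\mu})=\sum_{L'}\iota(L,L')\sum_s\iota_{L'}(G,H_s)A_\mu(H_s,L').
$$
For a Levi subgroup of $G^*$ that does not come from $G$, the right side is zero by \ref{levi}. So \ref{congruence} and \ref{levi}\,(1) give
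$$
T^G_{ell}(f_\mu)\equiv I^G_{disc}(f^u\otimes h_\mu)+\sum_H\iota(G,H)\sum_{L'\neq H}\frac{A_\mu(H,L')}{|W^H(L')|}.\eqno(1)
$$
Write $f^*$ for the transfer of $f$ to $G^*$. In \ref{elementary}\,(1), apply (iii) to each $H\neq G^*$. Since $\iota(G,G^*)=1$, we get
$$
T^G_{ell}(f_\mu)\equiv ST^{G^*}_{ell}(f^*_\mu)+\sum_{H\neq G^*}\iota(G,H)\sum_{L'}\frac{A_\mu(H,L')}{|W^H(L')|}.\eqno(2)
$$
Put
$$
\Theta(\mu)=I^G_{disc}(f^u\otimes h_\mu)-\sum_{H\neq G^*}\iota(G,H)S^H_{disc}((f^u\otimes h_\mu)^H).
$$
By the definition of $I^G_{disc}$ and by (iii) for the $H$, this is an exponential polynomial on all of $Y$. Comparing (1) and (2), we find
$$
\Theta(\mu)\equiv ST^{G^*}_{ell}(f^*_\mu)-\sum_{L\neq G^*}\frac1{|W(L)|}\,\cS^L\bigl(f^{*,u}_L\otimes\sigma^{G^*}_{L,\mu}\bigr).\eqno(3)
$$

Suppose that $G$ is quasi-split, and take $f^*=f$. Then $\Theta(\mu)=S^G_{disc}(f^u\otimes h_\mu)$, and (3) is assertion (iii). Suppose further that the stable orbital integrals of $f$ vanish. Then so do those of $f^u$ and of its constant terms, and the right side of (3) is zero. By \ref{negligible}\,(1), $\Theta$ is identically zero. Since $f^u\otimes h_0=|W|f$, we get $S^G_{disc}(f)=0$. This proves (i), and (ii) is then the definition of $S^G_{disc}$.

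Now let $G$ be arbitrary. We have just proved (iii) for $G^*$. So the right side of (3) is congruent to the exponential polynomial $S^{G^*}_{disc}(f^{*,u}\otimes h_\mu)$. By \ref{negligible}\,(1), $\Theta(\mu)$ is equal to it for every $\mu\in Y$. Taking $\mu=0$ gives (ii) and ends the proof.

\section{Classification of the discrete spectrum of the inner forms of $GL(n)$}
Here $p$ is arbitrary. Let $D$ be a central division algebra of degree $d$ over $F$. Let $G=GL(m,D)$ and $G^*=GL(n)$, with $n=md$, and let $Z$ be the centre. We need two local results from \cite{BHLS}. On $G(F_v)$, parabolic induction takes irreducible unitary representations to irreducible ones. For an irreducible unitary representation $\pi_v$ of $G^*(F_v)$, the distribution $f_v\mapsto\tr\pi_v(f_v^*)$ is either zero or an irreducible character up to sign. In the second case $\pi_v$ is called compatible.

\enonce{Theorem}{The discrete spectrum of $G$ has multiplicity one. For each of its constituents $\pi'$ there is a unique $\pi$ in the discrete spectrum of $GL(n)$ such that $\pi_v\simeq\pi'_v$ for almost all $v$. At every place, $\tr\pi'_v(f_v)=\pm\tr\pi_v(f^*_v)$. The map $\pi'\mapsto\pi$ is injective, and its image consists of the $\pi$ that are compatible everywhere.}

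The only elliptic datum is $G^*$, so Section \ref{stabilization} gives $I^G_{disc}(f)=I^{G^*}_{disc}(f^*)$. From here we follow Badulescu's argument over number fields \cite{B2}, by induction on $m$. Fix a large finite set of places and a system of Hecke eigenvalues outside it. By linear independence of the characters of the Hecke algebra, the identity holds for the terms with these eigenvalues.

A non-zero term of $I^{G^*}_{disc}$ comes from a representation $\rho^{\otimes k}$ of $GL(n/k)^k$, with $\rho$ discrete and $w$ a $k$-cycle. The induced representation is irreducible. Its coefficient is $1$ if $k=1$, and in general has absolute value at most $(k-1)!/(k!\,k)=k^{-2}$. By the description of the residual spectrum \cite{MWres} and the theorem of Jacquet and Shalika \cite{JS}, the eigenvalues determine $(k,\rho)$. By induction, the terms of $I^G_{disc}$ attached to proper Levi subgroups have the same description. At most one of them has the given eigenvalues, and it has the same $k$.

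If the eigenvalues correspond to no pair $(k,\rho)$, they do not occur in the discrete spectrum of $G$. If they correspond to a pair with $k\geq2$, linear independence of characters bounds every multiplicity in that part of the discrete spectrum by $2k^{-2}<1$, so again they do not occur. If $k=1$, the character of that part of the discrete spectrum is $f\mapsto\tr\rho(f^*)$. It is zero unless $\rho$ is compatible everywhere, and it is then the character of one irreducible representation. Enlarging the finite set of places gives all the assertions.

\begin{thebibliography}{99}

\bibitem{Ainv} J. Arthur, The trace formula in invariant form, Ann. of Math. 114 (1981).

\bibitem{Ainner} J. Arthur, On the inner product of truncated Eisenstein series, Duke Math. J. 49 (1982).

\bibitem{Aeis} J. Arthur, On a family of distributions obtained from Eisenstein series II, Amer. J. Math. 104 (1982).

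\bibitem{Acomb} J. Arthur, Endoscopic $L$-functions and a combinatorial identity, Canad. J. Math. 51 (1999).

\bibitem{Astable} J. Arthur, A stable trace formula I, J. Inst. Math. Jussieu 1 (2002); II, Invent. Math. 143 (2001); III, Ann. of Math. 158 (2003).

\bibitem{B1} A. I. Badulescu, Un r\'esultat de transfert et un r\'esultat d'int\'egrabilit\'e locale des caract\`eres en caract\'eristique non nulle, J. reine angew. Math. 565 (2003).

\bibitem{B2} A. I. Badulescu, Global Jacquet--Langlands correspondence, multiplicity one and classification of automorphic representations, Invent. Math. 172 (2008).

\bibitem{BHLS} A. I. Badulescu, G. Henniart, B. Lemaire, V. S\'echerre, Sur le dual unitaire de $GL_r(D)$, Amer. J. Math. 132 (2010).

\bibitem{BR} A. I. Badulescu, P. Roche, Global Jacquet--Langlands correspondence for division algebras in characteristic $p$, Int. Math. Res. Not. (2017).

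\bibitem{Ca} W. Casselman, The unramified principal series of $p$-adic groups I, Compositio Math. 40 (1980).

\bibitem{CCH} W. Casselman, J. Cely, T. Hales, The spherical Hecke algebra, partition functions, and motivic integration, Trans. Amer. Math. Soc. 371 (2019).

\bibitem{CL} P.-H. Chaudouard, G. Laumon, Le lemme fondamental pond\'er\'e II, Ann. of Math. 176 (2012).

\bibitem{D} P. Dillery, Rigid inner forms over local function fields, Adv. Math. (2023), and its sequel, Rigid inner forms over global function fields.

\bibitem{Fl} Y. Flicker, Regular trace formula and base change for $GL(n)$, Ann. Inst. Fourier 40 (1990).

\bibitem{GL} D. Gaitsgory, J. Lurie, Weil's conjecture for function fields; Vol. I, Ann. of Math. Studies 199 (2019).

\bibitem{GH} J. Gordon, T. Hales, Endoscopic transfer of orbital integrals in large residual characteristic, Amer. J. Math. 138 (2016).

\bibitem{HD} C. Halleck-Dub\'e, The weighted fundamental lemma for non-split groups, arXiv:2611.26750.

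\bibitem{Ha} G. Harder, \"Uber die Galoiskohomologie halbeinfacher algebraischer Gruppen III, J. reine angew. Math. 274/275 (1975).

\bibitem{JS} H. Jacquet, J. Shalika, On Euler products and the classification of automorphic forms II, Amer. J. Math. 103 (1981).

\bibitem{Ke} D. Keys, Reducibility of unramified unitary principal series representations of $p$-adic groups and class-1 representations, Math. Ann. 260 (1982).

\bibitem{KS} R. Kottwitz, D. Shelstad, Foundations of twisted endoscopy, Ast\'erisque 255 (1999).

\bibitem{Lab} J.-P. Labesse, Fonctions \'el\'ementaires et lemme fondamental pour le changement de base stable, Duke Math. J. 61 (1990).

\bibitem{LL} J.-P. Labesse, B. Lemaire, La formule des traces tordue pour les corps de fonctions, arXiv:2102.02538.

\bibitem{Laf} L. Lafforgue, Chtoucas de Drinfeld et conjecture de Ramanujan--Petersson, Ast\'erisque 243 (1997).

\bibitem{LS1} R. Langlands, D. Shelstad, On the definition of transfer factors, Math. Ann. 278 (1987).

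\bibitem{LS2} R. Langlands, D. Shelstad, Descent for transfer factors, The Grothendieck Festschrift II (1990).

\bibitem{M} C. M{\oe}glin, Classification et changement de base pour les s\'eries discr\`etes des groupes unitaires $p$-adiques, Pacific J. Math. 233 (2007).

\bibitem{MWres} C. M{\oe}glin, J.-L. Waldspurger, Le spectre r\'esiduel de $GL(n)$, Ann. Sci. \'Ecole Norm. Sup. 22 (1989).

\bibitem{MW} C. M{\oe}glin, J.-L. Waldspurger, Spectral decomposition and Eisenstein series, Cambridge Tracts in Math. 113 (1995).

\bibitem{Mo} L. Morris, Eisenstein series for reductive groups over global function fields I, II, Canad. J. Math. 34 (1982).

\bibitem{N} B. C. Ng\^o, Le lemme fondamental pour les alg\`ebres de Lie, Publ. Math. IH\'ES 111 (2010).

\bibitem{ND} T. Ngo Dac, Sur le d\'eveloppement spectral de la formule des traces d'Arthur--Selberg sur les corps de fonctions, Bull. Soc. Math. France 137 (2009).

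\bibitem{Ro} Z. Rosengarten, Tamagawa numbers and other invariants of pseudoreductive groups over global function fields, Algebra Number Theory 15 (2021).

\end{thebibliography}

\end{document}
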